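\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}
\newcommand{\bA}{\mathbf A}
\newcommand{\K}{\mathrm K}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\diag}{diag}

\title[Non-vanishing of almost all central values]{Non-vanishing of almost all central values of certain $L$-functions on $\GL(2)\times\GL(3)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

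\begin{abstract}
Let $g$ be a holomorphic Hecke eigen cusp form on $\SL_2(\Z)$ of weight $2$ modulo $4$. We prove that, for all but boundedly many weights $k\in[\K,2\K)$, the central value $L(1/2,g\times\Ad f)$ vanishes for at most $O((\log \K)^5)$ of the eigenforms $f$ of weight $k$. In particular, it is non-zero for $100\%$ of the level one eigenforms $f$. The proof is $2$-adic. We express the square root of the central value as a trace on the supersingular annulus of $X_0(2)$, where the Hecke operator $T_3$ behaves like a differential operator of order two.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and motivation}
For an even integer $k$, let $H_k$ be the set of Hecke eigen cusp forms $f=\sum_{N\ge1}a_f(N)q^N$ of weight $k$ on $\SL_2(\Z)$ with $a_f(1)=1$. Fix a further eigen cusp form $\phi$ of level one. The degree $6$ $L$-functions
\begin{equation}\label{family}
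L(s,\phi\times\Ad f),\qquad f\in\bigcup_{\K\le k<2\K}H_k,
\end{equation}
form a family with about $\K^2/16$ members. When their root number is $+1$, almost all of them are expected to be non-zero at the center $s=1/2$.

For an even Maass form $\phi$, these central values govern the equidistribution of the mass of $f$, and their first moment is the quantum variance computed by Luo and Sarnak \cite{LS}. Sugiyama and Tsuzuki \cite{ST} combined this with an exact formula for Hecke-twisted sums of triple products. Assuming $L(1/2,\phi)\ne0$, they found $\gg\K$ non-zero central values in \eqref{family}. This is roughly what a first moment and the convexity bound can give. Mollification would require the second moment, for which Young's large sieve \cite{Yo} yields only the trivial bound (see \cite{LQ}).

More is known in lower degree. A positive proportion of the values $L(1/2,\Ad f)$ are non-zero (\cite{Kh}, \cite{BF}). Using modular forms modulo $2$, Jin \cite{Ji} recently proved that $L(1/2,f)\neq0$ whenever $4\mid k$, and Hui Xue \cite{HuiX} obtained density one for every fixed quadratic twist of root number $+1$.

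We take the fixed form to be holomorphic, say $g\in H_{2\kappa}$. For $k>\kappa$ the root number of $L(s,g\times\Ad f)$ is $(-1)^{\kappa+1}$, so every central value vanishes if $\kappa$ is even. For odd $\kappa$ we confirm the expectation in a strong form.

\begin{thm}\label{main}
Let $g\in H_{2\kappa}$ with $\kappa$ odd. There is a constant $C(g)$ such that, for every $\K\ge2$, the inequality
\[
\#\{f\in H_k\mid L(1/2,g\times\Ad f)=0\}\le C(g)(\log\K)^5
\]
holds for all even $k\in[\K,2\K)$ with at most $C(g)$ exceptions. In particular, only $O_g(\K(\log\K)^5)$ members of the family \eqref{family} with $\phi=g$ vanish at the center.
\end{thm}

It follows that, for any finite set of such forms $g$, the central values are simultaneously non-zero for almost all $f$. The method has three limitations. It uses the algebraicity of $g$, so it says nothing about Maass forms $\phi$. It does not rule out the exceptional weights. The constant $C(g)$ comes from a compactness argument and is not explicit.

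\subsection{Description of main results}
\subsubsection{The trace formula}
Let $h=\sum c(D)q^D$ be the form of weight $\kappa+1/2$ in Kohnen's plus space attached to $g$, scaled to have algebraic coefficients. Thus $\sum c(4N-t^2)q^N\zeta^t$ is a Jacobi cusp form of weight $\kappa+1$ and index one. For even $k>\kappa$, let $P_k(t,N)$ be the coefficient of $x^{k-\kappa-1}$ in $(1-tx+Nx^2)^{-\kappa}$. By \cite[Theorem 3.1]{EZ} there are numbers $\mu_f$ such that
\begin{equation}\label{Ak}
\bA_k(N):=\sum_{t^2<4N}c(4N-t^2)P_k(t,N)=\sum_{f\in H_k}\mu_f\,a_f(N)\qquad(N\ge1).
\end{equation}
These are square roots of the central values, up to normalization (see \S\ref{sec4}).

Embed $\overline\Q$ in $\C$ and in $\C_2$. Let $v$ be the valuation of $\C_2$ with $v(2)=1$, and let $\cO$ be its valuation ring. The function $u=64\Delta(2\tau)/\Delta(\tau)$ is a coordinate on $X_0(2)$, and the supersingular locus is the annulus $\mathcal A=\{|v(u)|<6\}$. Put $\partial=q\,d/dq$. If $n\ge0$ is even and $H$ is a form of weight $-2n$, the Rankin--Cohen bracket
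\begin{equation}\label{RC}
M_H\phi=\sum_{s=0}^n\binom{n+s}{s}\binom{k+n-1}{n-s}\,\partial^{n-s}H\;\partial^s\phi
\end{equation}
is a differential operator on forms $\phi$ of weight $k$. In \S\ref{prim} we construct a form $G$ of weight $2-2\kappa$ on $\mathcal A$ with $\partial^{2\kappa-1}G=g$. For $f\in H_k$ we also construct a projector $e_f$ from the forms of weight $k$ on $\mathcal A$ onto the span of $f(\tau)$ and $f(2\tau)$.

\begin{thm}\label{trace}
Put $\gamma=2^{-\kappa}a_g(2)$. There is $C_g\in\C_2^\times$ such that, for all even $k>\kappa$ and all $f\in H_k$,
\[
\tr(e_fM_G)=C_g\,\frac{2^{3-k}a_f(2)^2-9-6\gamma}{2^{2-k}a_f(2)^2-9}\,\mu_f .
\]
\end{thm}

The left-hand side is a $2$-adic counterpart of the triple product $\langle\phi f,f\rangle$ studied in \cite{ST}. Related factorizations occur for Chow--Heegner points and for triple product $p$-adic $L$-functions of Hida families (\cite{DRS}, \cite{BCPV}). Here no form is ordinary at $2$, and it is essential that $C_g\ne0$ for every $g$.

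\subsubsection{Zeros of the trace}

\begin{thm}\label{count}
There are finitely many $k_i\in\Z_2$, depending only on $g$, such that
\[
\#\{f\in H_k\mid\tr(e_fM_G)=0\}\ll_g\Bigl(\log k+\sum_i v(k-k_i)\Bigr)^5 .
\]
\end{thm}

Near the circle $v(u)=0$, the eigenvalue equation for $T_3$ is equivalent to a differential equation of order two, which depends analytically on the eigenvalue and the weight. The forms $f\in H_k$ give parameters at which all solutions are single-valued. These parameters lie in a Cantor-like set. Off this set, the variation of the Floquet exponent under the perturbation $M_G$ defines an analytic function. We show that this function is not identically zero. We then show that $\tr(e_fM_G)$ can vanish only very near one of the few zeros of its local approximations.

That $2$-adic eigenforms resemble monomials on this circle was found in weight zero by Loeffler \cite{Lo}, building on Buzzard--Calegari \cite{BC}. The analogy with quantum chaos is suggested in \cite{Ca}. Our induction is an explicit form of the Frobenius descent of Christol and Dwork \cite{CD}, with resonances removed as in Eliasson's reducibility scheme \cite{El}.

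\subsection{Organization}
Theorem \ref{trace} is proved in \S2, and Theorem \ref{count} in \S3. They are combined in \S4 to give Theorem \ref{main}. The appendix, \S5, computes $T_3$ on the annulus and can be read independently.

\section{Proof of Theorem \ref{trace}}

\subsection{Primitives and projectors}\label{prim}
For $k=4m+2\iota$ with $m\in\Z$ and $\iota\in\{0,1\}$, put
\[
\omega_k=\bigl(\eta(\tau)^{16}/\eta(2\tau)^8\bigr)^m(\partial u/u)^\iota .
\]
Away from $u=\infty$, a form of weight $k$ on $\Gamma_0(2)$ is $\omega_k\phi(u)$ with $\phi$ analytic, and we identify it with $\phi$. Holomorphic modular forms are the polynomials of degree at most $m$. Let $M_k^\dagger$ (resp.\ $\mathcal R_k$) be the space of forms defined on $v(u)>6-\varepsilon$ (resp.\ $6>v(u)>6-\varepsilon$) for some $\varepsilon>0$. Let $S_k^\dagger\subset M_k^\dagger$ consist of those vanishing at $u=0$. The usual operators $U$, $V$ at $2$ and $T_p$ ($p$ odd) act on these spaces. We have $UV=1$, and $T_2=U+2^{k-1}V$ on forms of level one.

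For $\phi,\psi$ of weights $k$ and $2-k$, let $\langle\phi,\psi\rangle=\CT(\phi\psi)$, where $\CT$ is the constant term in $u$. This is the residue of the differential attached to their product. In weight two $U$ is a trace of differentials, so it preserves residues. Hence
\begin{equation}\label{adj}
\langle V\phi,\psi\rangle=\langle\phi,U\psi\rangle,\quad
\langle\phi,V\psi\rangle=\langle U\phi,\psi\rangle,\quad
\langle T_p\phi,\psi\rangle=p^{k-1}\langle\phi,T_p\psi\rangle .
\end{equation}
The annihilator of $S_k^\dagger$ in $\mathcal R_{2-k}$ is $M^\dagger_{2-k}$.

We use two results of Coleman \cite{Co}. The differential operator $\partial^{k-1}:M^\dagger_{2-k}\to M_k^\dagger$ has finite-dimensional cokernel, and generalized eigenvectors of $U$ of slope less than $k-1$ are classical. We also use that every $T_p$ is locally nilpotent on level one cusp forms modulo $2$ (see \cite{NS}), so that $v(a_f(p))>0$ for all $p$. In particular both roots of $x^2-a_f(2)x+2^{k-1}$ have slope less than $k-1$.

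\begin{lem}\label{primitive}
Let $f\in H_k$. There is a form $F$ of level one and weight $2-k$ on the disc $v(j)>0$ such that $\partial^{k-1}F=f$ and $T_pF=p^{1-k}a_f(p)F$ for all primes $p$. Moreover
\[
F^\circ:=(1-VU)F=(1-2^{1-k}a_f(2)V+2^{1-k}V^2)F
\]
lies in $S^\dagger_{2-k}$ and has $q$-expansion $\sum_{2\nmid N}N^{1-k}a_f(N)q^N$.
\end{lem}

\begin{proof}
The Gauss--Manin connection is trivial on the deformation disc of the supersingular curve $E_0/\overline\F_2$. Hence $\partial^{k-1}$ is surjective on $v(j)>0$, and its kernel is the space of $\mathrm{Aut}(E_0)$-invariants in $\mathrm{Sym}^{k-2}H^1_{\rm cris}(E_0)\otimes\C_2$. All three $2$-isogenies reduce to Frobenius, whose square is $2$ up to an automorphism. Therefore $T_2^2=9\cdot2^{-k}$ on this kernel, and by Deligne's bound $2^{1-k}a_f(2)$ is not an eigenvalue there. Since $T_p\partial^{k-1}=p^{k-1}\partial^{k-1}T_p$, exactly one primitive $F$ of $f$ has the required $T_2$-eigenvalue. Uniqueness gives the other eigenvalues.

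Both $U$ and $V$ act on the finite-dimensional spaces $M_k^\dagger/\partial^{k-1}M_{2-k}^\dagger$ and $\ker(\partial^{k-1}|\mathcal R_{2-k})$, so $U$ is injective on each. The first injectivity gives $(1-VU)f=\partial^{k-1}F'$ with $F'\in M^\dagger_{2-k}$. The second gives $(1-VU)(F-F')=0$.
\end{proof}

On level one forms $V$ is a multiple of the Atkin--Lehner involution. Thus $F$ and $VF$ are defined on all of $\mathcal A$. We let $G$ be the primitive of $g$ given by the lemma.

\begin{lem}\label{proj}
We have $\langle f,VF\rangle\ne0$, and
\[
e_f\phi=\frac{\langle\phi,VF\rangle f-2^{k-1}\langle\phi,F\rangle Vf}{\langle f,VF\rangle}
\]
is a projector. On $S_k^\dagger$ it is the Hecke equivariant projector onto the span of $f$ and $Vf$.
\end{lem}

\begin{proof}
By \eqref{adj} and Lemma \ref{primitive}, the functionals $\langle\cdot,F\rangle$ and $\langle\cdot,VF\rangle$ on $S_k^\dagger$ are killed by $U^2-a_f(2)U+2^{k-1}$ and by $T_p-a_f(p)$ for odd $p$. By classicality and multiplicity one, they factor through the Hecke equivariant projector. They are linearly independent, since otherwise a non-zero combination of $f$ and $Vf$ would lie in $\partial^{k-1}M_{2-k}^\dagger$, where all slopes are at least $k-1$. So they pair perfectly with $f$ and $Vf$.

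The product $fF$ is regular on the disc $v(j)>0$, so $\langle Vf,VF\rangle=\langle f,F\rangle=0$. Hence $\langle f,VF\rangle=\langle Uf,F\rangle=-2^{k-1}\langle Vf,F\rangle$, and the lemma follows.
\end{proof}

\subsection{A fixed point formula}
Let $D\equiv7\pmod 8$, and let $\cG$ be a $2$-adic modular form of weight zero. Let $\PP_D(\cG)$ be the sum of the values of $\cG$ at the elliptic curves whose endomorphism ring contains the order of discriminant $-D$. These curves are ordinary at $2$. Put $\PP_D=0$ for $D<0$.

For $N=2^jN'$ with $N'$ odd, put $T_N^\dagger=U^jT_{N'}$. For $t$ odd and $N$ even, let $\alpha$ be the unit root and $\bar\alpha$ the other root of $x^2-tx+N$. Let $P_k^+(t,N)$ and $P_k^-(t,N)$ be the residues of $x^{k+n-1}(x^2-tx+N)^{-n-1}$ at $\alpha$ and at $\bar\alpha$. Explicitly,
\begin{equation}\label{Pplus}
P_k^+(t,N)=\frac{\alpha^{k-1}}{(\alpha-\bar\alpha)^{n+1}}\sum_{s=0}^n\binom{n+s}{s}\binom{k+n-1}{n-s}\Bigl(\frac{\alpha}{\bar\alpha-\alpha}\Bigr)^s .
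\end{equation}
For $n=\kappa-1$ we have $P_k=P_k^++P_k^-$. The next lemma is a variant of Koike's trace formula \cite{Ko}.

\begin{lem}\label{fixed}
Let $n\ge0$ and $N$ be even, and let $H\in S^\dagger_{-2n}$. Then
\[
\tr(T_N^\dagger M_H\,|\,S_k^\dagger)=-\sum_{t>0\ \mathrm{odd}}(t^2-4N)^{n/2}P_k^+(t,N)\,\PP_{4N-t^2}(\partial^nH).
\]
\end{lem}

\begin{proof}
Let $\mathcal Y$ be the curve of pairs $(E,C)$, where $E$ lies in the disc $v(u)\ge6-\varepsilon$ and $C$ is a subgroup of order $N$ meeting the canonical subgroup trivially. Put $u_1=u(E)$ and $u_2=u(E/C)$. Then $T_N^\dagger\phi$ is the trace along $u_1$ of $\chi\,\phi(u_2)$, for an analytic function $\chi$ on $\mathcal Y$. Near the boundary $|u_2|<|u_1|$. Adding the diagonal entries in the basis $u^i$ ($i\ge0$), we see that the left-hand side is the sum of the residues on $\mathcal Y$ of
\[
\chi\cdot\Bigl(M_H\frac1{u_1-u}\Bigr)\Big|_{u=u_2}\,du_1 .
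\]
There is no pole at a cusp. Indeed, $u_1$ and $u_2$ vanish there to different orders, and the coefficients of $M_H$, as a polynomial in $u\,d/du$, vanish at $u=0$. The other poles are the pairs $(E,\pm\alpha)$, where $E$ is ordinary and $\alpha$ is an endomorphism of degree $N$ acting on the Lie algebra by a unit. Such a pair is determined by the odd trace $t>0$ and by one of the curves occurring in $\PP_{4N-t^2}$.

By continuity we may assume that $H$ is a monomial in $u$, and compute each residue over $\C$. A change of coordinate or of trivialization alters the Cauchy kernel by a regular kernel. We may therefore use the coordinate $\zeta=(\tau-\tau_E)/(\tau-\bar\tau_E)$, in which the bracket \eqref{RC} keeps its shape. The relevant branch of $T_N^\dagger$ is $\phi(\zeta)\mapsto N^{-1}\alpha^k\phi(y\zeta)$ with $y=\alpha/\bar\alpha$. Only the $n$-th Taylor coefficient of $H$ contributes, and the residue is
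\[
\frac{\alpha^k}{N}\,\delta^nH(\tau_E)\sum_{s=0}^n\binom{n+s}{s}\binom{k+n-1}{n-s}\frac{y^s}{(1-y)^{s+1}},
\]
where $\delta$ is the Shimura--Maass derivative. By \eqref{Pplus} this equals $-(\alpha-\bar\alpha)^nP_k^+(t,N)\,\delta^nH(\tau_E)$. Finally, $\delta^nH$ and $\partial^nH$ agree at ordinary CM points by Katz \cite{Ka}.
\end{proof}

\subsection{CM periods}
From now on $n=\kappa-1$. The following is a $2$-adic analogue of the Gross--Kohnen--Zagier theorem \cite{GKZ}. Its proof combines the modularity criterion used by Zagier \cite{Za} with the reduction modulo $2$ that appears in Jin's work \cite[\S3]{Ji}.

\begin{prop}\label{gkz}
We have $c(7)\ne0$, and there is $C_0\ne0$ such that $\PP_D(\partial^nG^\circ)=C_0(-D)^{-n/2}c(D)$ for all positive $D\equiv7\pmod8$.
\end{prop}

\begin{proof}
We work over a finite extension of $\Q_2$ with residue field $\F$. Let $\mathcal W$ be the space of bounded series $b=\sum_{0<D\equiv7\,(8)}b(D)q^D$ such that
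\[
b^\flat=\sum_{N\ge1}\Bigl(\sum_{t>0\ \mathrm{odd}}b(8N-t^2)\Bigr)q^N
\]
is a $2$-adic modular form of weight $2$ in the sense of \cite{Se}. We show that both sides of the asserted identity define eigenvectors in $\mathcal W$, and that the eigenspace is a line.

Let $\cG\in S_0^\dagger$ and $k\in\{0,2\}$. Put $\mathcal F_k=\sum_N\tr(T_N^\dagger U\cG\,|\,S_k^\dagger)q^N$. The coefficient of $u^i$ in a form is a finite combination of its Fourier coefficients, and $a_l(T_N^\dagger\psi)=a_N(T_l^\dagger\psi)$. So each diagonal entry contributes a $2$-adic form of weight $k$ to $\mathcal F_k$. These contributions tend to zero, because $U\cG$ is compact and the $T_N^\dagger$ are uniformly bounded. (The powers of $U$ are bounded on $q$-expansions, hence on its finite-dimensional slope zero part, and they tend to zero on the complement.) Thus $\mathcal F_k$ is a $2$-adic form of weight $k$. In the case $n=0$ of Lemma \ref{fixed} we have $P_2^+-NP_0^+=1$, so
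\[
\Bigl(\sum\PP_D(\cG)q^D\Bigr)^\flat=2\partial\mathcal F_0-\mathcal F_2 .
\]
By continuity, $\sum\PP_D(\cG)q^D\in\mathcal W$ for every $2$-adic cusp form $\cG$ of weight zero.

Take $\cG=\partial^nG^\circ=\sum_{2\nmid N}N^{-\kappa}a_g(N)q^N$ and call the resulting series $b_1$. Modulo the maximal ideal, $\cG\equiv\Delta\equiv u/64$. Hence $\cG$ takes a unit value at every curve with good ordinary reduction. Since $-7$ has class number one, $b_1(7)\ne0$.

Next let $b_2(D)=(-D)^{-n/2}c(D)$ for $D\equiv7\pmod8$. We have $b_2\ne0$ by \cite[Lemma 3]{Ji}, or by \cite{KZ} and \cite{FH}. For $e\ge0$, the series $\sum_{N,t}(4N-t^2)^ec(4N-t^2)q^N$ is a quasimodular form of level one and weight $\kappa+1+2e$ \cite[\S3]{EZ}, hence a $2$-adic form of that weight. Let $e$ tend to $+\infty$ in $\mathbb R$ and to $-n/2$ in $\Z_2$. The terms with $t$ even disappear and the weight tends to $2$. Applying $U$ shows that $b_2\in\mathcal W$.

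The Hecke relations for Heegner divisors and for $h$ show that $b_1$ and $b_2$ both satisfy
\begin{equation}\label{hecke}
b(p^2D)+\Bigl(\frac{-D}p\Bigr)b(D)+p\,b(D/p^2)=p^{-n}a_g(p)\,b(D)\qquad(p\ \text{odd}).
\end{equation}
It suffices to prove that $b(7)\ne0$ for every non-zero $b\in\mathcal W$ satisfying \eqref{hecke}. Scale $b$ to be integral with reduction $\bar b\ne0$. Since $\Delta\equiv\sum_{t>0\ \rm odd}q^{t^2}$, we have $\bar b\Delta=\bar b^\flat(q^8)\in\F[\Delta^8]$. So $\bar b\in\Delta^7\F[\Delta^8]$. The reduction of \eqref{hecke} reads $T_p^2\bar b=0$. By \cite[Th\'eor\`eme 6.1]{NS} and the examples following it, the common kernel of $T_3^2$ and $T_5^2$ on the span of the odd powers of $\Delta$ is spanned by $\Delta,\Delta^3,\Delta^5,\Delta^7$. Hence $\bar b$ is a non-zero multiple of $\Delta^7$.
\end{proof}

\subsection{The proof of Theorem \ref{trace}}
Fix an odd $N'$ and consider
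\[
\mathcal Z(x)=\sum_{j\ge0}\bA_k(2^jN')x^j=\sum_{f\in H_k}\frac{\mu_fa_f(N')}{1-a_f(2)x+2^{k-1}x^2}.
\]
Insert \eqref{Ak}, and write each pair $(t,j)$ as $(2^it_0,j_0+2i)$ with $t_0$ odd or $j_0\le1$. We have $P_k(2t,4N)=2^{k-\kappa-1}P_k(t,N)$ and
\[
c(4D)+\Bigl(\frac{-D}2\Bigr)2^{\kappa-1}c(D)+2^{2\kappa-1}c(D/4)=a_g(2)c(D)
\]
for $D\equiv0,3\pmod 4$. Put $y=2^{k-1}x^2$ and sum over $i$. The finitely many pairs with $j_0=0$, or with $t_0$ even, contribute a polynomial $R$ in the formula
\[
(1-\gamma y+y^2/2)\mathcal Z(x)=R(x)+(1-y/2)\sum_{j\ge1}x^j\sum_{t\ \rm odd}c(2^{j+2}N'-t^2)P_k(t,2^jN').
\]
Split $P_k=P_k^++P_k^-$. The part with $P_k^-$ converges for $v(x)>1-k$. By Lemma \ref{fixed} and Proposition \ref{gkz}, the sum with $P_k^+$ is the meromorphic function
\[
-2C_0^{-1}\tr\bigl(xU(1-xU)^{-1}T_{N'}M_{G^\circ}\bigr).
\]

Let $\alpha,\beta$ be the roots of $x^2-a_f(2)x+2^{k-1}$. They have complex absolute value $2^{(k-1)/2}$, so their generalized $U$-eigenspaces consist of old cusp forms, and $y\neq2$ at $x=1/\alpha,1/\beta$. Compare principal parts at these two points, and let $N'$ vary to separate the forms $f$. We find that $\tr(e_f(1-xU)^{-1}M_{G^\circ})$ has the same principal parts there as
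\[
-\frac{C_0}{2}\cdot\frac{\mu_f\,(1-\gamma y+y^2/2)}{(1-y/2)(1-\alpha x)(1-\beta x)} .
\]
Multiplying by $-dx/x$ and adding the residues gives
\begin{equation}\label{depleted}
\tr(e_fM_{G^\circ})=-\frac{C_0}2\,\mu_f\,\frac{4(\alpha/\beta+\beta/\alpha)-1-6\gamma}{2(\alpha/\beta+\beta/\alpha)-5}.
\end{equation}

It remains to replace $G^\circ$ by $G$. For $H\in\mathcal R_{-2n}$ we have $UM_{VH}=2^nM_HU$ and $M_{VH}V=2^nVM_H$. Also $Uf=a_f(2)f-2^{k-1}Vf$ and $2^{k-1}UF=a_f(2)F-VF$. Hence, by \eqref{adj},
\begin{align*}
\langle f,VF\rangle\tr(e_fM_{VH})&=2^n\bigl(\langle M_HUf,F\rangle-2^{k-1}\langle M_Hf,UF\rangle\bigr)\\
&=2^n\bigl(\langle M_Hf,VF\rangle-2^{k-1}\langle M_HVf,F\rangle\bigr).
\end{align*}
That is, $\tr(e_fM_{VH})=2^n\tr(e_fM_H)$. Lemma \ref{primitive} now gives $\tr(e_fM_{G^\circ})=(3/2-\gamma)\tr(e_fM_G)$. Since $|\gamma|\le\sqrt2$ in $\C$, the theorem follows from \eqref{depleted}. \qed

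\begin{lem}\label{seed}
For each $\iota\in\{0,1\}$ there are $k\equiv2\iota\pmod4$ and $f\in H_k$ with $\tr(e_fM_G)\ne0$.
\end{lem}

\begin{proof}
We have
\[
\sum_{f\in H_k}\mu_f\bigl(2^{3-k}a_f(2)^2-9-6\gamma\bigr)=2^{3-k}\bA_k(4)-(5+6\gamma)\bA_k(1).
\]
On the progression $k\equiv2\iota\pmod4$, the right-hand side is an exponential polynomial in $k$. The exponential $((3+\sqrt{-7})/4)^k$ arises only from the two equal terms $t=\pm3$ of $\bA_k(4)$. Its coefficient is $c(7)$ times a non-zero polynomial. So the right-hand side is not identically zero.
\end{proof}

\section{Proof of Theorem \ref{count}}

Fix $\iota\in\{0,1\}$, write $k=4m+2\iota$, and put $\theta=u\,d/du$. For a Laurent series $\phi=\sum\phi_ru^r$ with coefficients in a Banach space, put
\[
v(\phi)=\min_r v(\phi_r),\qquad v^*(\phi)=\min_r\bigl(v(\phi_r)-|r|/4\bigr).
\]
These measure $\phi$ on the \emph{circle} $v(u)=0$ and on the \emph{annulus} $|v(u)|\le1/4$. Analytic functions of parameters are measured by their supremum. A bar denotes reduction modulo the maximal ideal of the constants. The letter $C$ denotes constants depending only on $g$, and $K$ denotes a finite extension of $\Q_2$, enlarged when necessary.

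\subsection{A differential system of rank two}
The following is proved in \S\ref{app}.

\begin{prop}\label{T3}
There are $\ell_r\in\Z_2\langle b,m\rangle$ $(r\in\Z)$ such that, for every integer $m$, the operator $\cL=\sum_ru^r\ell_r(\theta,m)$ is a non-constant affine function of $T_3$ acting on forms of weight $4m+2\iota$ on the circle. They have the following properties.
\begin{enumerate}
\item $\ell_r(b,m)=\ell_{-r}(m-b,m)$, $\ \ell_0\equiv b(m-b)\pmod 8$, and $v(\ell_r)\ge|r|$.
\item If $b,m\in\Z+2\cO$, then $v(\ell_r(b,m))\ge3|r|-1$. If moreover $b\equiv\iota\pmod2$, then $v(\ell_{-1}(b,m))\ge3$.
\end{enumerate}
\end{prop}

Regard $(\lambda,m)$ as variables in the closed unit bidisc. Let $\mathcal D$ be the ring of series $\sum_j\phi_j\theta^j$, with $\phi_j$ analytic in $(u,\lambda,m)$ and $v^*(\phi_j)\to\infty$. The operator $M=M_G$ is polynomial in $m$, so it lies in $\mathcal D$. The operator $\lambda-\cL$ differs from $\theta^2-m\theta+\lambda$ by a term with $v^*>0$. Repeated division with remainder therefore converges, and gives a unique Weierstrass factorization
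\[
\cL-\lambda=\mathcal U\cdot(\theta^2-p_1\theta-p_0),\qquad\mathcal U\in\mathcal D^\times,
\]
with $p_0,p_1$ functions. The process uses only sums, products and $\theta$-derivatives. Hence it preserves subadditive lower bounds for the valuations of the Laurent coefficients, and the coefficients of $u^r$ in $p_0,p_1$ have valuation at least $|r|$.

The equation $\cL\phi=\lambda\phi$ is equivalent to the system
\begin{equation}\label{system}
\theta y=Ny,\qquad N=\begin{pmatrix}0&1\\p_0&p_1\end{pmatrix},\qquad y=\begin{pmatrix}\phi\\ \theta\phi\end{pmatrix}.
\end{equation}
The substitution $(u,\theta)\mapsto(u^{-1},m-\theta)$ fixes $\cL$. By uniqueness $p_1(u)+p_1(u^{-1})=2m$, so
\begin{equation}\label{trN}
\CT\tr N=m .
\end{equation}
A \emph{gauge} is an invertible matrix $Z$ of Laurent series. It replaces $N$ by $Z^{-1}NZ-Z^{-1}\theta Z$, and changes $\CT\tr N$ by an integer.

For $X\in\mathcal D$, write $\mathcal U^{-1}X\equiv x_0+x_1\theta$ modulo $\mathcal D(\cL-\lambda)$, and put $N[X]=\left(\begin{smallmatrix}0&0\\x_0&x_1\end{smallmatrix}\right)$. Differentiating the factorization shows that $N[1]=\partial N/\partial\lambda$. Thus $\CT\tr N[1]=0$.

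\begin{lem}\label{classical}
The eigenvalues $\lambda_f$ of $\cL$ on the forms $f\in H_k$ are distinct. At $(\lambda_f,m)$ the system \eqref{system} has a fundamental matrix $Y$ with $v(Y^{\pm1})\ge-\log_2m$ and $v^*(Y^{\pm1})\ge-Ck$. Put $\Gamma[X]=\CT(Y^{-1}N[X]Y)$. Then $\Gamma[1]$ is invertible of trace zero, and
\[
\tr(e_fX)=-\tr(\Gamma[1]\Gamma[X])/\det\Gamma[1].
\]
\end{lem}

\begin{proof}
The solution space has dimension at most two and contains $f$ and $Vf$. This gives the first claim. Choose a basis $\phi_1,\phi_2$ of it consisting of integral polynomials with independent reductions, and let $Y$ be their Wronskian matrix.

Put $\varphi=\phi_1/\phi_2$. Its reduction is non-constant of degree at most $m$. So some $\varphi^{(j)}/j!$ with $1\le j\le m$ has Gauss valuation zero. Divided derivatives do not lower the Gauss valuation, so
\[
v(\det Y)=v(\varphi')\le v\bigl(\varphi^{(j)}/(j-1)!\bigr)=v(j)\le\log_2m .
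\]
Since $\theta\det Y=p_1\det Y$, the polynomial $\det Y$ has no zero on the annulus. It is therefore dominated there by a single monomial, and the bounds follow.

The forms $\psi=F,VF$ are killed by the transpose of $\cL-\lambda$. So $\mathcal U^t\psi$ is the second entry of a row vector $y^*$ with $\theta y^*=-y^*N$, and $\langle X\phi,\psi\rangle=\CT(y^*N[X]y)$ for every solution $\phi$. Each such $y^*$ is a constant combination of the rows of $Y^{-1}$. By Lemma \ref{proj}, $\Gamma[1]$ is invertible and $\tr(e_fX)=\tr(\Gamma[1]^{-1}\Gamma[X])$. Finally $\tr\Gamma[1]=\CT\tr N[1]=0$.
\end{proof}

\subsection{Split systems}
In this subsection $\vartheta y=Ny$ is any system of rank two on the circle, in a variable $w$, with $\vartheta=w\,d/dw$. We write $A=\CT N$. We say that $N=\sum N_rw^r$ has \emph{type} $(\sigma,\delta)$, where $\sigma>0$, if the valuations of the entries of each $N_r$ are at least
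\[
\begin{pmatrix}|\sigma r|&|\sigma r-\delta|\\|\sigma r+\delta|&|\sigma r|\end{pmatrix}.
\]
The matrices of a given type form a closed ring.

Put $\varrho(x)=\sup_{r\in\Z}v(x+r)$. A system over a complete field is \emph{split} if, over a finite extension, some gauge turns it into
\begin{equation}\label{splitform}
\diag(\nu_1,\nu_2)+P,\qquad\nu_1,\nu_2\ \text{constant},\quad v(P)>\varrho(\nu_1-\nu_2).
\end{equation}
When $\nu_1,\nu_2$ are integral, this condition is preserved by the substitution $w=u^{2^s}$, which multiplies $N$ by $2^s$.

We use one formula twice. Suppose $N=N^++N^-$ is decomposed according to a $\Z/2$-grading, and that an odd element $W$ solves
\begin{equation}\label{riccati}
\vartheta W=N^-+[N^+,W]-WN^-W .
\end{equation}
Then the gauge $1+W$ turns $N$ into the even element $N^++N^-W$.

\begin{lem}\label{split}
The system \eqref{splitform} is diagonalized by a gauge $1+W$ with $v(W)\ge v(P)-\varrho(\nu_1-\nu_2)$. The solutions of $\vartheta\rho=[N,\rho]$ form a space of dimension two. Up to sign, exactly one of them satisfies $\tr\rho=0$ and $\rho^2=1$.
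\end{lem}

\begin{proof}
Grade by diagonal and off-diagonal matrices. On the latter, $\vartheta-\ad\diag(\nu_1,\nu_2)$ has an inverse of valuation $-\varrho(\nu_1-\nu_2)$. So \eqref{riccati} is solved by contraction. In the new gauge the same invertibility forces $\rho$ to be diagonal, and hence constant.
\end{proof}

\begin{lem}\label{even}
Let $N$ have type $(\sigma,\delta)$ with $0\le\delta\le\sigma/2$. Suppose that its coefficients lie in a complete field, or in $\cO_K[[z]]$ with $\tr A$ constant. We allow a finite extension of constants.
\begin{enumerate}
\item If $\tr\bar A\in\F_2$, some gauge turns $N$ into a series $N'$ in $w^2$ of type $(\sigma,\delta')$, with constant term $A'$. If $\tr\bar A=0$, then $\delta'=\delta$ and $\bar A'=\bar A$. If $\tr\bar A=1$, then $\delta'=\sigma-\delta$, and $\bar A'$ is scalar, equal to an eigenvalue of $\bar A$.
\item Over a field, the system is split if $\tr\bar A\notin\F_2$. It is also split if the difference $x$ of the eigenvalues of $A'$ satisfies $\varrho(x)<\sigma$.
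\end{enumerate}
\end{lem}

\begin{proof}
(1) Suppose first that $\tr\bar A=1$. If $\delta>0$, then $\bar A$ is diagonal. If $\delta=0$, diagonalize $A$ by Hensel's lemma. Now apply the gauge $\diag(1,w^{-1})$ and interchange the basis vectors. The type becomes $(\sigma,\sigma-\delta)$, and the reduction becomes a constant scalar.

In both cases we now have $v(N-A)>0$ and $\tr\bar A=0$. The latter implies $(\ad\bar A)^2=0$. Grade by the parity of the exponent of $w$. On odd series $\vartheta\equiv1\pmod2$. So the square of the map $W\mapsto\vartheta^{-1}(N^-+[N^+,W]-WN^-W)$ is a contraction on odd series of the given type. Its fixed point solves \eqref{riccati} and has $v(W)>0$.

(2) In the first case $A$ can be diagonalized integrally, and $\varrho(\nu_1-\nu_2)=0$.

In the second case, write $A'=(a_{ij})$. From $(a_{11}-a_{22})^2=x^2-4a_{12}a_{21}$ we get $v(A'-a_{11})\ge\min(\delta',v(x))$. Also $v(N'-A')\ge2\sigma-\delta'\ge\sigma$. Make $A'$ upper triangular by an integral conjugation. If $v(x)\le\delta'$, a further integral conjugation makes it diagonal. Otherwise its upper right entry has valuation at least $\delta'$, and a diagonal conjugation balances this against the bound $2\sigma-\delta'$ for the lower left entry of $N'$. Either way we reach \eqref{splitform} with $v(P)\ge\sigma$.
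\end{proof}

\subsection{A tree of discs}
The system \eqref{system} has type $(1,0)$, while the induction below needs $\sigma>2$. We therefore make the first step by hand.

\begin{lem}\label{first}
Consider the three bidiscs, with $z\in\cO$,
\[
m\in1+2\cO,\ \lambda=2z;\qquad\quad m\in2\cO,\ \lambda=e(m-e)+4z\quad(e=0,1).
\]
Over each of them, a gauge on the annulus turns \eqref{system} into $2N_1(u^2)$. Here $N_1$ has type $(3,1)$ in the first case and $(3,0)$ in the others, and $\det\overline{\CT N_1}$ is monic in $z$ of degree $2$ or $1$ respectively.
\end{lem}

\begin{proof}
Put $w=u^2$ and write $\phi=u^{b_1}\phi_1(w)+u^{b_2}\phi_2(w)$ with $b_2=b_1+1$. Then $\theta$ acts on $\phi_i$ as $2\vartheta+b_i$. So $\cL-\lambda$ becomes a $2\times2$ matrix of operators in $w$ and $\vartheta$, to which Proposition \ref{T3}(2) applies. We call the term $u^r\ell_r$ a shift by $r$.

In the first case take $b_1=-\iota$. We claim that $(\cL-\lambda)/2$ has type $(3,1)$. For $r=\pm1$ this requires $v(\ell_r)\ge2$ between the exponents $b_1$ and $b_2$, and $v(\ell_r)\ge3$ between $b_2$ and $b_1+2$. For $|r|\ge2$ it suffices that $v(\ell_r)\ge(3|r|+3)/2$. All of these hold. Moreover $(\cL-\lambda)/2\equiv\vartheta+\diag(z+c_1,z+c_2)\pmod 2$ with $c_i$ independent of $z$. Weierstrass division turns it into $\vartheta-N_1$, as required.

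In the other cases take $b_1=e$. The second diagonal entry is $1$ modulo $2$, so we can eliminate $\phi_2$. Even shifts have valuation at least $5|r|/2$. Odd shifts have valuation at least $(5|r|+1)/2$ if they start from an exponent $b\equiv\iota$, and at least $(5|r|-1)/2$ otherwise. Every term created by the elimination contains one odd shift of each kind. So the remaining operator, divided by $-4$, is congruent to $\vartheta^2-(m/2-e)\vartheta+z$ modulo $2$. For $j\ne0$ its coefficient of $w^j$ has valuation at least $5|j|-2\ge3|j|$. Division gives a companion matrix $N_1$ of type $(3,0)$.

Modulo the equations, $(\phi,\theta\phi)$ is expressed through $(\phi_1,\phi_2)$, respectively $(\phi_1,\vartheta\phi_1)$, by a matrix $Z$. The matrix $u^{-b_1}Z$ equals $\left(\begin{smallmatrix}1&u\\b_1&b_2u\end{smallmatrix}\right)$ up to an error with $v^*\ge3/4$, respectively $\left(\begin{smallmatrix}1&0\\e&2\end{smallmatrix}\right)$ up to an error with $v^*\ge7/4$. So $Z$ is invertible on the annulus.
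\end{proof}

From now on, points are points in the sense of Berkovich. Fix $m\in\Z_2$. We call the one or two $\lambda$-discs given by Lemma \ref{first} the discs of \emph{level one}. Put $\sigma_s=2+2^{s-1}$, so that $\sigma_1=3$ and $\sigma_{s+1}=2\sigma_s-2$.

\begin{prop}\label{tree}
The discs of level one are the roots of trees of closed discs. Each disc $B$ of level $s$, with coordinate $z$ over some $K$, has the following properties.
\begin{enumerate}
\item There is a gauge $Z_B$, analytic on $B$, with $v(Z_B^{\pm1})\ge-Cs$ and $v^*(Z_B^{\pm1})\ge-C2^s$, which turns \eqref{system} into $2^sN_B(u^{2^s})$. Here $N_B$ has type $(\sigma_s,\delta)$ for an integer $0\le\delta\le\sigma_s/2$.
\item The matrix $A_B=\CT N_B$ has constant trace in $\Z_2$. The degree $d_B$ of $\det\bar A_B$ in $z$ satisfies $1\le d_B\le4s$.
\item The children of $B$ are disjoint subdiscs, whose degrees add up to $2d_B$. Their radii in the coordinate $z$ lie between $1/4$ and $4^{-1/(8s)}$.
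\item The system is split at every point of $B$ outside its children.
\end{enumerate}
\end{prop}

\begin{proof}
Suppose $B$ has been constructed, and write $A=A_B$, $\sigma=\sigma_s$. By \eqref{trN}, $2^s\tr A\in m+\Z$. Since $\tr A$ is integral, it lies in $\Z_2$.

\emph{The children.} Call a residue disc of $B$ \emph{special} if the eigenvalues of $\bar A$ on it lie in $\F_2$. There are finitely many of these. Take one, centered at $z=0$, and apply Lemma \ref{even}(1) over $\cO_K[[z]]$, followed if necessary by the scalar gauge $w$. Then $\tr A'\in2\Z_2$, and $\det\bar A'$ vanishes at $0$, say to order $d'$.

If $\tr A$ is even, then $\det\bar A'$ is $\det\bar A$ or $\det\bar A+1$. If it is odd, then $d'$ is twice the order of $\det\bar A$. In both cases the numbers $d'$ add up to $2d_B$. Moreover $d'\le d_B$ unless $\tr A$ is odd and $\delta=0$. Indeed, if $\tr A$ is odd and $\delta>0$, then $\bar A=\diag(\bar a,\bar a+1)$ and $d'\le2\deg\bar a=d_B$.

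The children in this residue disc are the components of $\{v(\det A')\ge2\}$. Up to a unit, $\det A'$ is a monic integral polynomial of degree $d'$. So these components are closed discs of radius between $1/4$ and $4^{-1/d'}$. On each of them $\det A'/4$ has non-constant reduction, and the degrees add up to $d'$.

\emph{The new system.} On a child write $N'=2N''(w^2)$. If $\delta'\ge1$, the off-diagonal entries of $A'$ are divisible by $2$. So are the diagonal ones, because $2\mid\tr A'$ and $4\mid\det A'$. Comparing the remaining coefficients shows that $N''$ has type $(2\sigma-2,\delta'-1)$.

If $\delta'=0$, let $\Lambda$ be the standard lattice over the ring $\cO_K\langle z\rangle$ of the child. This ring is regular of dimension two. So the reflexive hull of $\Lambda+\frac12A'\Lambda$ is projective. It is free, since its reduction is a projective $\F[z]$-module. It lies between $\Lambda$ and $\frac12\Lambda$, and it is stable under $A'/2$, whose characteristic polynomial is integral. In a basis of this lattice the constant term of $N''$ is integral, and its $r$-th coefficient has valuation at least $2\sigma|r|-2$. Thus it has type $(2\sigma-2,0)$.

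\emph{The bounds.} The gauge used at level $s$ is a product of constant matrices of bounded size, monomials of degree at most $2\cdot 2^s$ in $u$, and a matrix of type $(\sigma,\delta')$. The same holds for its inverse. Since $\delta'\le\sigma$ and $2^s/4\le\sigma/2$, these have $v\ge-C$ and $v^*\ge-C2^s$. This gives (1).

Along a branch the degree can increase, by a factor at most $2$, only when $\delta=0$ and $\delta'=\sigma_s$. The child then has $\delta=\sigma_s-1$, and $\delta$ drops by at most one at each later step. So the next increase occurs at a level at least $s+\sigma_s\ge2s$. This gives $d_B\le4s$.

\emph{Splitting.} At a point of $B$ outside the children, form $A'$ as above, or by applying Lemma \ref{even}(1) at that point if its residue disc is not special. Then $x=2\nu-\tr A'$, where $\nu$ is an eigenvalue of $A'$. In a special residue disc $0<v(\nu)<1$, and elsewhere $\bar\nu\notin\F_2$. Hence $\varrho(x)<2<\sigma$, and Lemma \ref{even}(2) gives (4).
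\end{proof}

Since $\sum1/s$ diverges, the radii tend to zero uniformly with the level.

For $f\in H_k$, the point $\lambda_f$ lies in a disc of every level. Indeed, $\cL\equiv\theta(m-\theta)\pmod4$ on Laurent series. So $\lambda_f\equiv b(m-b)\pmod 4$ for some integer $b$, and $\lambda_f$ lies in a disc of level one. The system is not split at $\lambda_f$, because there $\theta\rho=[N,\rho]$ has four independent solutions. Now apply (4).

\subsection{The functions $\Sigma_X$}
Let $\Omega$ be the set of points of the closed unit bidisc over $\C_2$ at which \eqref{system} is split. For $X\in\{1,M\}$ and $\rho$ as in Lemma \ref{split}, put
\[
\Sigma_X=\bigl(\CT\tr(\rho N[X])\bigr)^2 .
\]

\begin{prop}\label{nonzero}
The set $\Omega$ is open, and $\Sigma_X$ is analytic on it. There is a connected component $\Omega_0$ of $\Omega$ which, for every $m\in\Z_2$ and every $s$, contains the complement of the discs of level $s$ in the discs of level one. Neither $\Sigma_1$ nor $\Sigma_M$ vanishes identically on $\Omega_0$.
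\end{prop}

\begin{proof}
Let $\xi\in\Omega$. A finite extension of its completed residue field comes from a finite \'etale cover of a neighborhood \cite[Theorem 3.4.1]{Be}. Approximate the gauge in \eqref{splitform}, its inverse and the $\nu_i$ by data defined on that cover. By compactness of $\Z_2$, the strict inequality in \eqref{splitform} then holds uniformly on a smaller neighborhood. The contraction in Lemma \ref{split} converges uniformly there. So $\Sigma_X$ is analytic on the cover, and it descends by the uniqueness of $\pm\rho$.

Apply Lemma \ref{even} to \eqref{system}, which has type $(1,0)$. By \eqref{trN}, $x$ is congruent to $m$ modulo $2$, up to an integer. Hence $\Omega$ contains the connected set $\{v(m^2-m)<1\}$. Let $\Omega_0$ be its component.

In each bidisc of Lemma \ref{first}, consider the points for which $m$ is arbitrary and $z$ is the Gauss point over $m$. They form a connected set. At such a point the eigenvalues of $\overline{\CT N_1}$ are transcendental over the residue field of $m$, while the trace depends only on $m$. So either the first alternative of Lemma \ref{even}(2) holds, or $\varrho(x)\le1$, and the point is split. This set contains the Gauss point of the bidisc. That point is a limit of points with $v(m^2-m)<1$, obtained by slightly enlarging the $m$-disc. So the whole set lies in $\Omega_0$. A closed disc minus finitely many smaller closed discs is connected, so the second claim follows from Proposition \ref{tree}(4).

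Take $f$ as in Lemma \ref{seed}, fix the corresponding $m$, and put $\varepsilon=\lambda-\lambda_f$. Let $W=\theta^{-1}(Y^{-1}N[1]Y-\Gamma[1])$, evaluated at $\lambda_f$. This converges on the circle, since everything is analytic on the annulus. The gauge $Y(1+\varepsilon W)$ turns the system into $\varepsilon\Gamma[1]+O(\varepsilon^2)$. The Gauss points of small discs around $\lambda_f$ lie in $\Omega_0$. At these points $\varrho(c\varepsilon)=v(c\varepsilon)$ for constants $c\ne0$. By Lemma \ref{split}, as the radius tends to zero, $\Sigma_X$ tends to
\[
-\tr(\Gamma[1]\Gamma[X])^2/\det\Gamma[1].
\]
This is non-zero for $X=1$ and $X=M$ by Lemma \ref{classical}.
\end{proof}

For a function $\Psi$ defined at the Gauss point of $B$, let $v_B(\Psi)$ be its valuation there. After scaling, $\Psi$ reduces to a rational function of $z$. Let $n_B(\Psi)$ be the degree of the numerator minus that of the denominator. If $\Psi$ is meromorphic on $B$, this is the number of its zeros minus the number of its poles.

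Define the following, all analytic on $B$:
\begin{gather*}
\rho_B=2A_B-\tr A_B,\qquad Q_B=\rho_B^2=(\tr A_B)^2-4\det A_B,\\
b_B[X]=\CT\tr\bigl(\rho_BZ_B^{-1}N[X]Z_B\bigr).
\end{gather*}
The function $Q_B$ has at most $d_B$ zeros, all in special residue discs. At the Gauss point of $B$, the difference $x$ of the eigenvalues of $A_B$ has $\varrho(x)\le1$, while $v(N_B-A_B)\ge\sigma_s/2>2^s/4$. Diagonalizing $A_B$ loses at most $1$ in valuation. So Lemma \ref{split} and Proposition \ref{tree}(1) give
\begin{equation}\label{approx}
v_B\bigl(\Sigma_X-b_B[X]^2/Q_B\bigr)\ge2^s/8\qquad(s\ge s_0),
\end{equation}
with $s_0$ depending only on $g$. We also require $s2^{-s}\le2^{-7}$ for $s\ge s_0$.

\begin{prop}\label{bounds}
There are finitely many $m_i\in\Z_2$ with the following property. Let $m\in\Z_2$ and $1+\sum_iv(m-m_i)\le\ell<\infty$. Then every disc $B$ of level $s\ge s_0$ satisfies
\[
v_B(\Sigma_X)\le Cs(\ell+s^2),\qquad n_B(\Sigma_X)\le C(\ell+s^2).
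\]
\end{prop}

\begin{proof}
\emph{Level $s_0$.} Fix $m_0\in\Z_2$ and one of its discs of level one. Remove finitely many open discs of $z$-radius less than $4^{-s_0}$ which cover all the discs of some deep level. What remains is a connected affinoid $\mathcal X$. By compactness, $\mathcal X\times D\subset\Omega_0$ for a small disc $D$ around $m_0$, in the coordinates $(z,m)$.

Since $\Omega_0$ is connected and normal, $\Sigma_X$ does not vanish identically on $\mathcal X\times D$. Write $\Sigma_X=(m-m_0)^e\Psi$ with $\Psi(\cdot,m_0)\ne0$. On $\mathcal X$, the function $\Psi(\cdot,m_0)$ is a rational function times a unit congruent to $1$. So its $v_B$ and $n_B$ are bounded over all discs $B$ of radius at least $4^{-s_0}$. The same bounds hold for $\Psi(\cdot,m)$ when $m$ is close to $m_0$. Covering $\Z_2$ by finitely many such neighborhoods, with centers $m_i$, we obtain $v_B(\Sigma_X)\le C\ell$ and $n_B(\Sigma_X)\le C$ at level $s_0$.

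\emph{From $B$ to its children.} Suppose $v_B(\Sigma_X)\le V_s$ and $n_B(\Sigma_X)\le n_s$ with $V_s\ge n_s\ge1$. Let $S>s$ be minimal with $2^S>48V_s$, and let $B_j$ be the descendants of $B$ of level $S$. The function $\Sigma_X$ is analytic on the complement in $B$ of the special residue discs of the $B_j$.

Let $\Psi_j$ be the sum of the Mittag-Leffler principal parts of $\Sigma_X-b_{B_j}[X]^2/Q_{B_j}$ at the special residue discs of $B_j$. It is analytic outside those discs, with valuation at least $2^S/8$ by \eqref{approx}. Then $\Sigma'=\Sigma_X-\sum_j\Psi_j$ extends meromorphically to $B$, with at most
\[
p=\sum_jd_{B_j}=2^{S-s}d_B\le2^S/32
\]
poles. It has the same $v_B$ and $n_B$ as $\Sigma_X$, so it has at most $n_s+p$ zeros. A child $B'$ has radius at least $1/4$. Therefore
\[
n_{B'}(\Sigma')\le n_s+p,\qquad v_{B'}(\Sigma')\le V_s+2(n_s+p)<2^S/8 .
\]
By the last inequality, the same bounds hold for $\Sigma_X$.

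We may thus take $n_{s+1}=n_s+Cs(1+2^{-s}V_s)$ and $V_{s+1}=V_s+2n_{s+1}$, starting from $V_{s_0}=n_{s_0}=C\ell$. Then $V_s\le2sn_s$, so $n_{s+1}\le(1+Cs^22^{-s})n_s+Cs$. The product of the factors $1+Cs^22^{-s}$ converges, and the proposition follows.
\end{proof}

\subsection{The proof of Theorem \ref{count}}
Put $k_i=4m_i+2\iota$ and $\ell=\log k+\sum_iv(k-k_i)$. We may assume that $k$ is large and $\ell^5\le k$, since otherwise the bound is trivial. Choose $s$ and $J$ with
\[
\ell^3\le2^s<2\ell^3,\qquad k\le2^J<2k .
\]

\begin{lem}\label{few}
A disc $B$ of level $J$ contains $O(\ell)$ of the points $\lambda_f$, $f\in H_k$.
\end{lem}

\begin{proof}
Let $\mathcal V$ be the span of the evaluation maps $\mathrm{ev}_f$ at these points, inside the Banach dual of $K\langle z\rangle$. It is a $K\langle z\rangle$-module. Consider the Laurent series
\[
y=Z_B^{-1}\sum_{\lambda_f\in B}c_f\binom{f}{\theta f}\,\mathrm{ev}_f\qquad(c_f\in K)
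\]
with coefficients in $\mathcal V^2$. They form a space whose dimension is the number to be bounded. They satisfy $\theta y=2^JN_B(u^{2^J})y$. This forces $y$ to be a series $\sum_jy_ju^{2^Jj}$, because on any other class of exponents modulo $2^J$ the operator $\theta$ raises valuations by less than $J$.

Since $Z_By$ is a polynomial of degree at most $m$, we have $v^*(y)\ge v(y)-C2^J$. So if $v(y)=0$, then $\bar y_j=0$ for $|j|>4C$, and $(j-\bar A_B)\bar y_j=0$ for all $j$. The kernel of $j-\bar A_B$ on the dual of $\F[z]^2$ has dimension $\deg\det(j-\bar A_B)=d_B$. Hence our space has dimension $O(d_B)=O(J)$.
\end{proof}

Now let $B$ be a disc of level $s$. Since $v^*(Z_B^{-1}N[1]Z_B)\ge-C2^s$, there is a constant $j_0$ such that its coefficients of $u^r$ with $|r|>j_02^s$ have valuation at least $2^s$. Consider the functions
\begin{equation}\label{list}
b_B[1],\qquad b_B[M],\qquad Q_B-j^2\quad(0\le j\le j_0).
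\end{equation}
By \eqref{approx} and Proposition \ref{bounds}, each has $v_B=O(\ell^2)$ and has $O(\ell)$ zeros in $B$.

\begin{lem}\label{near}
Let $\lambda_f\in B$. If the disc of level $J$ containing $\lambda_f$ contains no zero of the functions \eqref{list}, then $\tr(e_fM)\ne0$.
\end{lem}

\begin{proof}
That disc has radius at least $4^{-J}$ in the coordinate of $B$. So the functions \eqref{list} have valuation $O(\ell^2)$ at $\lambda_f$. We evaluate everything at $\lambda_f$ and drop the subscript $B$. We write $\approx$ for equality up to a term of valuation at least $2^s/4-O(\ell^2)$. Thus $N_B\approx A$.

For $0<|r|\le j_02^s$, the operator $r-2^s\ad A$ has an inverse of valuation at least $-O(\ell^2)$. This is clear if $2^s\nmid r$. If $r=2^sj$, it follows from $\det(j-\ad A)=j^2(j^2-Q)$. For $r=0$ we use that $(\ad A)^2=Q$ on the traceless matrices orthogonal to $\rho$, and that $\CT\tr N[1]=0$. Solving coefficient by coefficient, we find $W$ with $v(W)\ge-O(\ell^2)$ and
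\[
Z^{-1}N[1]Z\approx\frac{b[1]}{2Q}\,\rho+\theta W-[2^sN_B(u^{2^s}),W].
\]
Conjugate this by the fundamental matrix $Z^{-1}Y$, which loses $O(\ell)$ in valuation by Lemma \ref{classical}. The last two terms become a $\theta$-derivative. Hence
\[
\Gamma[1]\approx\frac{b[1]}{2Q}\CT R,\qquad R=Y^{-1}Z\rho Z^{-1}Y .
\]
Since $\rho$ commutes with $A$, we have $\theta R\approx0$. Since $v^*(R)\ge-Ck$, the coefficients of $R$ beyond $|r|=O(k)$ are $\approx0$. On the remaining non-constant coefficients, division by $r$ loses only $O(\log k)$. Thus $R\approx\CT R$, and
\[
\tr(\Gamma[1]\Gamma[M])\approx\frac{b[1]}{2Q}\CT\tr\bigl(RY^{-1}N[M]Y\bigr)=\frac{b[1]\,b[M]}{2Q}.
\]
The right-hand side has valuation $O(\ell^2)$, whereas $2^s\ge\ell^3$. So the left-hand side is non-zero, and Lemma \ref{classical} applies.
\end{proof}

By Proposition \ref{tree}(3) there are $O(\ell^3)$ discs of level $s$. So $O(\ell^4)$ discs of level $J$ contain a zero of one of the functions \eqref{list}. By Lemmas \ref{few} and \ref{near}, $\tr(e_fM_G)$ vanishes for $O(\ell^5)$ forms $f\in H_k$. Treating both values of $\iota$ proves Theorem \ref{count}. \qed

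\section{Quantitative non-vanishing}\label{sec4}

We use Qiu's period formula \cite[Theorem 4.5]{Qi} (see also \cite[\S6]{PV}). Consider the integral over $\SL_2(\Q)\backslash\SL_2(\mathbb A)$ of a product of three vectors, taken from the representations generated by $h$, by the Jacobi theta function, and by $\bar f$. The formula expresses its absolute square as a multiple of $L(1/2,g\times\Ad f)$. In particular, all these integrals vanish when the central value does. For level one, explicit versions are due to Ichino \cite{Ic} when $k=\kappa+1$, and to Hang Xue \cite{HangX} for all $k>\kappa$.

The Jacobi form attached to $h$ has a theta decomposition $h_0\theta_0+h_1\theta_1$. Up to a constant, $\sum_N\bA_k(N)q^N$ is the sum of the Rankin--Cohen brackets of $h_i$ and $\theta_i$ \cite[\S5]{EZ}. Its Petersson product with $f$, which is $\mu_f\|f\|^2$, is therefore a sum of the integrals above. Hence, for $k>\kappa$,
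\begin{equation}\label{central}
L(1/2,g\times\Ad f)=0\quad\Longrightarrow\quad\mu_f=0 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}]
Let $k>\kappa$. By \eqref{central} and Theorem \ref{trace}, every $f\in H_k$ with vanishing central value is counted in Theorem \ref{count}. For each $i$, at most one integer $k\in[\K,2\K)$ satisfies $v(k-k_i)>\log_2\K$. For all other weights, Theorem \ref{count} gives the bound $O_g((\log\K)^5)$. The exceptional weights, and those with $k\le\kappa$, contain $O_g(\K)$ forms in total.
\end{proof}

\section{Appendix: an explicit formula for $T_3$ on the dyadic annulus}\label{app}

We prove Proposition \ref{T3}.

\subsection{Weights divisible by four}
The functions
\[
P=\frac{\eta(2\tau)^8\eta(3\tau)^4}{\eta(\tau)^4\eta(6\tau)^8},\qquad
Q=\frac{\eta(\tau)^8\eta(6\tau)^4}{\eta(2\tau)^4\eta(3\tau)^8}
\]
are coordinates on $X_0(6)$. Put $p=P-1$. Comparing divisors and initial $q$-coefficients gives
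\[
Q=1-8/p,\qquad u=64P^3p^{-4}Q^{-3}.
\]
The circle $v(p)=3/2$ covers the circle $v(u)=0$ with degree four, so it is the full preimage. Let $k=4m$ and $a=m-b$. Replacing $\tau$ by $3\tau$ multiplies $\omega_ku^b$ by $Q^{-2a}P^{-2b}$. Hence $3^{1-k}T_3u^b$ is $u^b$ times the trace of $Q^{-2a}P^{-2b}$ down to $X_0(2)$. This means that
\[
3^{1-k}T_3u^b=\sum_rc_ru^{b-r},\qquad c_r=\CT_p\Bigl(Q^{-2a}P^{-2b}\,u^r\cdot\Bigl(-p\frac{d\log u}{dp}\Bigr)\Bigr),
\]
where $-p\,d\log u/dp=3/P+3/Q-2$. The substitution $p\mapsto-8/p$ interchanges $P$ and $Q$ and inverts $u$. So $c_{-r}$ is obtained from $c_r$ by interchanging $a$ and $b$.

For $r=0$, binomial expansion gives
\[
c_0=4+\sum_{j\ge1}\frac{(-8)^j}{j!^2}\,(16ab+6jm)\prod_{i=1}^{j-1}(4ab+2mi+i^2).
\]
The terms with $j\ge3$ are divisible by $2^{10}$. Let $c_*(m)$ be the value of this series at $ab=0$. The terms $j=1,2$ show that $c_0-c_*(m)\equiv2^7(1+10m)ab\pmod{2^{10}}$. We put
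\[
\cL=\frac{3^{1-k}T_3-c_*(m)}{2^7(1+10m)},
\]
so that $\ell_0\equiv ab\pmod 8$.

For $r\ge1$, integration by parts gives
\begin{multline*}
c_r=-\frac{2^{6r+1}}r\sum_{j\ge0}(-8)^j\biggl\{b\binom{3r-2b-1}{4r-1+j}\binom{-3r-2a}{j}\\
+8a\binom{3r-2b}{4r+1+j}\binom{-3r-2a-1}{j}\biggr\}.
\end{multline*}
For $x\in\Z+2^e\cO$ we have $v\binom xN\ge-v(\lfloor N/2^e\rfloor!)$. We use this with $e=1$ when $a,b\in\cO$, and with $e=2$ when $a,b\in\Z+2\cO$.

Call $b\binom{3r-2b-1}{4r-1}$ the leading term. Every other term is $8^i$ times an integral multiple of two binomial coefficients, where $i\ge1$ and the lower indices add up to $4r-1+2i$. Using $v(N!)\le N-1$ for $N\ge1$, we find that these terms contribute to $\ell_{-r}$ with valuation at least
\[
4r-2-v(r)\quad(e=1),\qquad5r-2-v(r)\quad(e=2).
\]
For $r\ge2$, the leading term contributes with valuation at least $4r-4-v(r)\ge r$ when $e=1$, and at least $5r-4-v(r)\ge3r-1$ when $e=2$. For $r=1$, its contribution is a unit times $2b^2(b-1)$. This has valuation at least $1$ on $\cO$, at least $2$ on $1+2\cO$, and at least $3$ on $2\cO$. This proves the proposition for $\iota=0$.

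\subsection{Weights congruent to two modulo four}
Let $k=4m+2$. By \eqref{adj}, $T_3$ is $3^{k-1}$ times the transpose of $T_3$ in weight $-4m$. So we may take $\ell_r(-b-r,-m)$ as the new coefficients, where $\ell_r$ is the function just constructed. The symmetry, the congruence for $\ell_0$ and the general bounds are unchanged. The improved bound for $r=-1$ now holds when $1-b\in2\cO$, as required for $\iota=1$. \qed

\begin{thebibliography}{99}
\bibitem{BF} O. Balkanova and D. Frolenkov, \emph{Non-vanishing of symmetric square $L$-functions in the weight aspect}, arXiv:2609.09942.
\bibitem{Be} V. Berkovich, \emph{\'Etale cohomology for non-Archimedean analytic spaces}, Publ. Math. IH\'ES 78 (1993).
\bibitem{BCPV} K. B\"uy\"ukboduk, D. Casazza, A. Pal and C. de Vera-Piquero, \emph{On the Artin formalism for triple product $p$-adic $L$-functions: Chow--Heegner points vs. Heegner points}, arXiv:2409.08645.
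\bibitem{BC} K. Buzzard and F. Calegari, \emph{Slopes of overconvergent $2$-adic modular forms}, Compos. Math. 141 (2005).
\bibitem{Ca} F. Calegari, \emph{Congruences between modular forms}, Arizona Winter School notes, 2013.
\bibitem{CD} G. Christol and B. Dwork, \emph{Modules diff\'erentiels sur des couronnes}, Ann. Inst. Fourier 44 (1994).
\bibitem{Co} R. Coleman, \emph{Classical and overconvergent modular forms}, Invent. Math. 124 (1996); \emph{Classical and overconvergent modular forms of higher level}, J. Th\'eor. Nombres Bordeaux 9 (1997).
\bibitem{DRS} H. Darmon, V. Rotger and I. Sols, \emph{Iterated integrals, diagonal cycles and rational points on elliptic curves}, Publ. Math. Besan\c con (2012).
\bibitem{EZ} M. Eichler and D. Zagier, \emph{The theory of Jacobi forms}, Progr. Math. 55, Birkh\"auser, 1985.
\bibitem{El} L. H. Eliasson, \emph{Floquet solutions for the $1$-dimensional quasi-periodic Schr\"odinger equation}, Comm. Math. Phys. 146 (1992).
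\bibitem{FH} S. Friedberg and J. Hoffstein, \emph{Nonvanishing theorems for automorphic $L$-functions on $\GL(2)$}, Ann. of Math. 142 (1995).
\bibitem{GKZ} B. Gross, W. Kohnen and D. Zagier, \emph{Heegner points and derivatives of $L$-series II}, Math. Ann. 278 (1987).
\bibitem{Ic} A. Ichino, \emph{Pullbacks of Saito--Kurokawa lifts}, Invent. Math. 162 (2005).
\bibitem{Ji} S. Jin, \emph{Zagier's central period conjecture and determination of eigenforms by fixed quadratic twists}, arXiv:2612.28377.
\bibitem{Ka} N. Katz, \emph{$p$-adic interpolation of real analytic Eisenstein series}, Ann. of Math. 104 (1976).
\bibitem{Kh} R. Khan, \emph{Non-vanishing of the symmetric square $L$-function at the central point}, Proc. London Math. Soc. 100 (2010).
\bibitem{KZ} W. Kohnen and D. Zagier, \emph{Values of $L$-series of modular forms at the center of the critical strip}, Invent. Math. 64 (1981).
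\bibitem{Ko} M. Koike, \emph{On some $p$-adic properties of the Eichler--Selberg trace formula}, Nagoya Math. J. 56 (1975).
\bibitem{LQ} C. Li and Z. Qi, \emph{On the second moment of $L(1/2,\mathrm{As}(f)\times\phi)$}, arXiv:2607.13484.
\bibitem{Lo} D. Loeffler, \emph{Spectral expansions of overconvergent modular functions}, Int. Math. Res. Not. (2007).
\bibitem{LS} W. Luo and P. Sarnak, \emph{Quantum variance for Hecke eigenforms}, Ann. Sci. \'Ecole Norm. Sup. 37 (2004).
\bibitem{NS} J.-L. Nicolas and J.-P. Serre, \emph{Formes modulaires modulo $2$: structure de l'alg\`ebre de Hecke}, C. R. Math. Acad. Sci. Paris 350 (2012).
\bibitem{PV} A. Pal and C. de Vera-Piquero, \emph{Pullbacks of Saito--Kurokawa lifts and a central value formula for degree $6$ $L$-series}, Doc. Math. 24 (2019).
\bibitem{Qi} Y. Qiu, \emph{Periods of Saito--Kurokawa representations}, Int. Math. Res. Not. (2014).
\bibitem{Se} J.-P. Serre, \emph{Formes modulaires et fonctions z\^eta $p$-adiques}, Lecture Notes in Math. 350, Springer, 1973.
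\bibitem{ST} S. Sugiyama and M. Tsuzuki, \emph{Quantitative non-vanishing of central values of certain $L$-functions on $\GL(2)\times\GL(3)$}, arXiv:1805.00209.
\bibitem{HangX} Hang Xue, \emph{Central values of degree six $L$-functions}, J. Number Theory 203 (2019).
\bibitem{HuiX} Hui Xue, \emph{Proportion of Hecke eigenforms with nonzero central $L$-values II}, arXiv:2612.44072.
\bibitem{Yo} M. Young, \emph{On the spectral large sieve inequality for symmetric-squares}, Forum Math. 35 (2023).
\bibitem{Za} D. Zagier, \emph{Traces of singular moduli}, in: Motives, polylogarithms and Hodge theory, Part I, International Press, 2002.
\end{thebibliography}

\end{document}
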